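\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\newtheorem{remarki}[theoremi]{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}

\renewcommand*{\d}{\mathop{}\!\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F_N}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\ba}{\mathbf a}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\title[Ideal anyons and the Chern--Simons--Schr\"odinger equation]{Point fluxes, ideal anyons and the Chern--Simons--Schr\"odinger equation}
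\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the Chern--Simons--Schr\"odinger equation from the dynamics of $N$ ideal anyons with statistics parameter of order $1/N$, without smearing the fluxes and for every value of the total flux. For factorised Schwartz initial data, the one-particle density matrix converges at rate $N^{-1/2}$, uniformly over all times.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Ideal anyons}
For $x=(x^1,x^2)\in\R^2\setminus\{0\}$, let $\ba(x)=(-x^2,x^1)/|x|^2$ be the vector potential of a point flux $2\pi$ at the origin. A system of $N$ ideal anyons \cite{LM,Wil} with statistics parameter $\alpha$ is described by a symmetric function in $L^2(\R^{2N})$ and by the Hamiltonian
\[
H_N=\sum_{j=1}^N\Big(-i\nabla_j+\alpha\sum_{k\neq j}\ba(x_j-x_k)\Big)^2 .
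\]
As usual, $H_N$ is the Friedrichs extension from $C_c^\infty(\Omega_N)$, where $\Omega_N$ is the set of configurations of $N$ distinct points. We write $\F$ for its form domain. We take $N\geq4$ and
\[
\alpha=\frac{\beta}{N-1},\qquad \beta\neq0\text{ fixed}.
\]
The classical counterpart of this system is the Chern--Simons--Schr\"odinger equation of Jackiw and Pi \cite{JP},
\begin{equation}\label{eq:css}
i\partial_tu=(-i\nabla+\beta\ba*|u|^2)^2u-2\beta(\ba*\mathbf j)u+4\pi|\beta||u|^2u,
\end{equation}
where $\mathbf j=\Re\big(\bar u(-i\nabla+\beta\ba*|u|^2)u\big)$ and $\ba*\mathbf j$ includes a scalar product. It is the Hamiltonian flow of
\[
\E(u)=\int_{\R^2}\big|(-i\nabla+\beta\ba*|u|^2)u\big|^2+2\pi|\beta|\int_{\R^2}|u|^4 .
\]
We prove that \eqref{eq:css} governs the evolution under $H_N$ as $N\to\infty$. The obstacle is that $\ba$ just fails to be locally square-integrable. Smooth product states have infinite energy, and the projection of a particle on a smooth function does not preserve $\F$. Replacing the point fluxes by their mean even gives the wrong equation, since it misses the last term of \eqref{eq:css}.

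For a normalised symmetric $\Psi_0$, let $\Psi_t=e^{-itH_N}\Psi_0$, and let $\gamma_t$ be its one-particle density matrix, with trace one. Let $u_t$ be the solution of \eqref{eq:css} started from $u_0$.

\begin{theoremi}\label{th:main}
Let $\beta\ne0$, $T>0$, and $u_0\in H^4(\R^2)$ with $\|u_0\|_{L^2}=1$. There is a constant $C$ such that for all $N\geq4$, all normalised symmetric $\Psi_0\in\F$ and all $|t|\leq T$,
\begin{equation}\label{eq:main}
1-\ip{u_t}{\gamma_tu_t}\leq C\Big(\tr\big|\gamma_0-\kb{u_0}{u_0}\big|+\Big|\frac{\ip{\Psi_0}{H_N\Psi_0}}N-\E(u_0)\Big|+\frac1N\Big).
\end{equation}
\end{theoremi}

To our knowledge, all earlier derivations of the dynamics concern \emph{extended} anyons, whose fluxes are spread over discs of radius $R>0$. Girardot and Lee \cite{GL} treat $R\gtrsim(\log N)^{-1/2+\delta}$ with $|\beta|$ small, on a finite time interval. The cubic term is then absent. Lee and Triay \cite{LT} treat all $\beta$ and $R=e^{-\kappa N}$ with $\kappa\in(0,\infty)$ fixed, where the cubic coefficient is $4\pi\beta\tanh(\beta\kappa)$. They obtain \eqref{eq:main} with $\log N/N$ in place of $1/N$, and with a constant which depends on $\kappa$. Theorem~\ref{th:main} settles the endpoint $\kappa=\infty$, with no logarithmic loss. For ground states of extended anyons, see \cite{LR,Vis}. The functional $\E$ was obtained as an upper bound for the energy of ideal anyons by Ataei, Lundholm and Girardot \cite{ALG}.

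\subsection{Estimates for all times}
Ideal anyons, unlike extended ones, have a conformal symmetry \cite{Jac,JP}. In the second part of the paper, we use it to remove the dependence on time. Let $\N_t=\sum_{j}(1-\kb{u_t}{u_t})_j$ be the number of particles outside the condensate. For $b\in(0,1]$, set
\begin{equation}\label{eq:w}
w(x)=|\beta|\log\min(|x|/b,1),
\end{equation}
and let $\Psi^b$ be the normalised positive multiple of
\[
\prod_{j<k}\min\Big(\frac{|x_j-x_k|}b,1\Big)^{|\alpha|}\ \prod_{j}\big(e^{-w*|u_0|^2}u_0\big)(x_j).
\]

\begin{theoremi}\label{th:uniform}
Let $\beta\neq0$ and let $u_0$ be a normalised Schwartz function. There are $b_0\in(0,\frac12)$ and $C$ such that for all $N\geq4$ and $b\leq b_0$, we have $\|\Psi^b-u_0^{\otimes N}\|^2\leq Cb$, and the evolution of $\Psi_0=\Psi^b$ satisfies
\[
\sup_{t\in\R}\ \ip{\Psi_t}{\N_t\Psi_t}\leq C\log(1/b).
\]
\end{theoremi}

For fixed $b$, the mean number of particles outside the condensate is thus bounded in both $N$ and $t$. By varying $b$, we also reach exact product states.

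\begin{corollaryi}\label{coro:product}
Under the same assumptions, let $\Psi_0=u_0^{\otimes N}$. There is a constant $C$ such that for all $N\geq4$ and $k\geq1$,
\[
\sup_{t\in\R}\big\|\mathbf 1_{\N_t\geq k}\Psi_t\big\|^2\leq C\,\frac{\log(1+k)}k
\qquad\text{and}\qquad
\sup_{t\in\R}\ \tr\big|\gamma_t-\kb{u_t}{u_t}\big|\leq\frac C{\sqrt N}.
\]
\end{corollaryi}

The corresponding trace norm bound for extended anyons is $Ce^{e^{Ct}}\sqrt{\log N/N}$ \cite[Corollary 1.2]{LT}.

\subsection{From magnetic impurities to anyons}
Each anyon sees the others as a cloud of weak point fluxes. Sauzedde \cite[Theorem 3]{Sau} determined the effect of such a cloud on a Brownian particle $X$ when the cloud is frozen and Poissonian (see \cite{DFO} for the homogeneous case). He separates the windings of $X$ by a cut-off. The \emph{bulk} produces the flux of the mean magnetic field $B$. The \emph{tail} produces a Cauchy variable, whose characteristic function contributes the factor $\exp(-\frac12\int|B|(X_s)\d s)$. In operator terms, the cloud acts as $(-i\nabla+\mathbf A)^2+|B|$, where $\curl\mathbf A=B$.

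This explains heuristically the last term of \eqref{eq:css}. Our proof has two steps. First, when $B$ has a constant sign, $(-i\nabla+\mathbf A)^2+|B|$ has the form $Q^*Q$ with $Q$ of first order. We compare the microscopic and effective systems at the level of $Q$, which is linear in the point fluxes and does obey a law of large numbers.

Second, we remove the singularity by a cut-off in distance, using a factor which can also be read as a Cauchy characteristic function. A Brownian motion started at $x$, with $0<|x|<b$, and stopped at distance $b$ from the origin winds by a Cauchy angle $\theta$ of scale $\log(b/|x|)$ \cite{Spi}. Thus $\mathbb E[e^{i\alpha\theta}]=(|x|/b)^{|\alpha|}$. Let $J$ be the normalised product of these factors over the fluxes seen by one particle. We replace an observable $M$ of that particle by $JMJ$. This operator preserves $\F$, and its commutator with $H_N$ can be computed exactly. The cut-off $b$ can then be kept independent of $N$, which is why \eqref{eq:main} contains no logarithm.

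Several other ingredients are borrowed. The factorisation is that of \cite{AC,JP}. The factors $|x_j-x_k|^{|\alpha|}$ are classical in anyon perturbation theory \cite{MO} and appear in the trial states of \cite{ALG}. We count excited particles as in \cite{KP,Pic}. Gr\"onwall arguments for the sum of an energy and a number of excitations, with correlations built into the observables, are found in \cite{BS,BK,LT}.

\begin{remarki}
The unitary group has no Feynman--Kac formula, so the proof is analytic.
\end{remarki}

\section{Notations}
A reflection of the plane changes the sign of $\beta$, so we assume $\beta>0$. Scalar products are antilinear on the left, and $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. A one-particle operator $M$ acting on $x_j$ is written $M_j$. For a function $K$ on $\R^2$, we write $K_{jk}=K(x_j-x_k)$.

\subsection{First order operators}\label{sec:first}
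Set
\[
D=\frac{\partial}{\partial x^1}+i\frac\partial{\partial x^2},\quad K(x)=-\beta\frac{x^1+ix^2}{|x|^2},\quad
Q_j=D_j+\frac1{N-1}\sum_{k\neq j}K_{jk},\quad Q^\phi=D+K*|\phi|^2 .
\]
For a real vector field $\mathbf A=(A^1,A^2)$, regular on the support of $f$, integration by parts gives
\begin{equation}\label{eq:square}
\|(D+iA^1-A^2)f\|^2=\|(-i\nabla+\mathbf A)f\|^2+\int(\curl\mathbf A)|f|^2 .
\end{equation}
Since $\curl\ba=2\pi\delta_0$, we get
\[
\ip\Psi{H_N\Psi}=\sum_j\|Q_j\Psi\|^2,\qquad \E(\phi)=\|Q^\phi\phi\|^2 .
\]
The first identity holds on $C_c^\infty(\Omega_N)$, hence on $\F$.

We will use that
\begin{equation}\label{eq:domain}
\Psi\in H^1(\R^{2N})\ \text{ and }\ \frac{\Psi}{|x_j-x_k|}\in L^2\text{ for all }j\neq k\quad\Longrightarrow\quad\Psi\in\F.
\end{equation}
To see this, multiply $\Psi$ by $\prod_{j<k}\chi(|x_j-x_k|/r)$, where $\chi$ is smooth, zero on $[0,1]$ and one on $[2,\infty)$. As $r\to0$, the product converges to $\Psi$ in the form norm, by dominated convergence. It remains to truncate at infinity and mollify.

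The gradient $F'$ of a real functional is defined by $\d F(\phi)[\psi]=2\Re\ip\psi{F'(\phi)}$, so that \eqref{eq:css} reads $i\partial_tu=\E'(u)$. We have $\E'(\phi)=(Q^\phi)^*Q^\phi\phi+W\phi$, where $W$ is the real function such that $\int Wh=2\Re\ip{Q^\phi\phi}{(K*h)\phi}$ for real $h$. Therefore
\begin{equation}\label{eq:gradient}
\Im\ip{\E'(\phi)}\psi=\Im\big\langle Q^\phi\phi,\ Q^\phi\psi+\big(K*(\bar\phi\psi-\phi\bar\psi)\big)\phi\big\rangle .
\end{equation}
Note that $K\in L^r+L^\infty$ for all $r\in[1,2)$. In particular, $K*(fg)$ is bounded for $f,g\in H^1$. Hence $\E'$ is a continuous polynomial map from $H^4$ to $H^2$, and from $H^2$ to $L^2$.

\subsection{Distance to the condensate}
Given a normalised $u\in H^4$, we write
\[
\rho=|u|^2,\qquad p=\kb uu,\qquad q=1-p,\qquad v=Q^uu\in H^3,\qquad V=\kb vu .
\]
For a normalised symmetric $\Psi\in\F$, we define
\[
R_j=Q_j\Psi-V_j\Psi,\qquad \nu^2=\|q_1\Psi\|^2+\frac1N,\qquad \eps^2=\nu^2+\|R_1\|^2 .
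\]
We write $\eps(\Psi,u)$ when the arguments matter. Finally, $S=(1-\Delta)^{3/8}$, so that $\|Sf\|=\|f\|_{H^{3/4}}$. Recall that $H^{3/4}(\R^2)\subset L^r$ for $2\leq r\leq8$.

Constants $C$ never depend on $N$ or $\Psi$. They may depend on $\beta$ and on a bound for $\|u\|_{H^4}$. They do not depend on $b$ unless we say so.

\subsection{Bulk and tail}
For $b\in(0,1]$, split $K=K^>+K^<$ with $K^<=K\mathbf 1_{|x|<b}$. The function $w$ of \eqref{eq:w} is even and nonpositive, and $Dw=-K^<$. It lies in $W^{1,8/5}\subset H^{3/4}$. By scaling, $\|w\|\leq Cb$ and $\|Sw\|\leq Cb^{1/4}$. Define
\begin{gather*}
\zeta_{1k}=w(x_1-x_k)-w*\rho(x_1),\qquad \zeta=\frac1{N-1}\sum_{k\geq2}\zeta_{1k},\qquad J=e^\zeta,\\
\xi=\frac1{N-1}\sum_{k\geq2}\big(K^>_{1k}-K^>*\rho(x_1)\big).
\end{gather*}
The factor $J$ removes the tail from $Q_1$:
\begin{equation}\label{eq:QJ}
Q_1J=J(Q^u_1+\xi).
\end{equation}
Since $\zeta\leq C$, we have
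\begin{equation}\label{eq:J}
J\leq C,\qquad |J-1|\leq C|\zeta|,\qquad|J-1-\zeta|\leq C\zeta^2 .
\end{equation}
Taking norms in the variable $x_1$ only, we define two functions of $(x_2,\dots,x_N)$:
\[
Z=\|\zeta\|_{H^{3/4}(\d x_1)},\qquad Y=\|\xi u\|_{L^2(\d x_1)} .
\]
Each has the form $\|\frac1{N-1}\sum_{k\geq2}h(x_k)\|_{\mathcal K}$, where $h$ takes values in a Hilbert space $\mathcal K$ and $\int h\rho=0$. Moreover,
\begin{equation}\label{eq:h}
\sup\|h\|_{\mathcal K}\leq Cb^{1/4}\ \text{ for }Z,\qquad \sup\|h\|_{\mathcal K}\leq C\sqrt{1+\log(1/b)}\ \text{ for }Y .
\end{equation}

\section{Former results}
Equation \eqref{eq:css} is the Chern--Simons--Schr\"odinger system in the Coulomb gauge, with a defocusing cubic term.

\begin{lemma}[\cite{Lim}]
For $u_0\in H^4$, equation \eqref{eq:css} has a unique solution $u\in C(\R,H^4)$. The quantities $\|u_t\|$ and $\E(u_t)$ are constant.
\end{lemma}

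By the mapping properties of $\E'$, this solution also lies in $C^1(\R,H^2)\cap C^2(\R,L^2)$.

\begin{lemma}[{\cite[Theorem 3.5]{Pin}}]\label{le:pinelis}
Let $d_1,\dots,d_n$ be independent centred random vectors in a separable Hilbert space, with norms at most $c$. Then $\mathbb P(\|\sum_kd_k\|\geq r)\leq2\exp(-r^2/(2nc^2))$ for all $r>0$.
\end{lemma}

The next averaging argument is standard in the counting method \cite{KP,Pic}. We include its proof.

\begin{lemma}\label{le:average}
Let $\Psi$ be normalised and symmetric, and let $I$ be a set of at least $N/2$ indices. Let $(G_l)_{l\in I}$ be copies of one bounded operator $G$, where $G_l$ acts on $x_l$ and on the variables with index outside $I$. Then
\[
\Big\|\frac1{|I|}\sum_{l\in I}q_lG_l\Psi\Big\|\leq2\|G\|\nu .
\]
The operator $G$ may map scalar functions to Hilbert space valued functions.
\end{lemma}
\begin{proof}
Expand the square. The diagonal terms contribute at most $\|G\|^2/|I|$. For $k\neq l$, we have $\ip{q_kG_k\Psi}{q_lG_l\Psi}=\ip{G_kq_l\Psi}{G_lq_k\Psi}$, whose modulus is at most $\|G\|^2\|q_1\Psi\|^2$.
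\end{proof}

\begin{corollary}\label{coro:ZY}
We have $\|Z\Psi\|\leq Cb^{1/4}\nu$ and $\|Y\Psi\|\leq C\sqrt{1+\log(1/b)}\,\nu$.
\end{corollary}
\begin{proof}
If $\int h\rho=0$, multiplication by $h$ equals $hq+qhp$. Apply the triangle inequality to the first part and Lemma~\ref{le:average} to the second, then use \eqref{eq:h}.
\end{proof}

\section{Mean-field limit}
In this section, $u=u_t$ with $|t|\leq T$, and $\Psi\in\F$ is normalised and symmetric. By density, it suffices to prove each estimate on $\Psi$ when $\Psi\in C_c^\infty(\Omega_N)$.

\subsection{Control of the excitations}
We first show that $\eps$ controls three quarters of a derivative of the excitations.

\begin{lemma}\label{le:sobolev}
We have $\|S_1q_1\Psi\|\leq C\eps$. For all $b\in(0,1]$, we also have $\|ZS_1\Psi\|\leq C\eps$.
\end{lemma}
\begin{proof}
Fix distinct points $x_2,\dots,x_N$, and let $f\in C_c^\infty(\R^2\setminus\{x_2,\dots,x_N\})$. By \eqref{eq:square} and the diamagnetic inequality $|\nabla|f||\leq|(-i\nabla+\mathbf A)f|$, we have $\|\nabla|f|\|\leq\|Q_1f\|$. Hence $\|f\|_{L^{16}}\leq C(\|Q_1f\|+\|f\|)$.

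The function $Q_1-D$ is an average of translates of $K$. It is thus bounded in $L^{16/9}+L^\infty$, independently of $N$ and of the points. By H\"older's inequality, $Df$ has norm at most $C(\|Q_1f\|+\|f\|)$ in $L^{8/5}+L^2\subset H^{-1/4}$. Since $D$ is elliptic,
\begin{equation}\label{eq:onebody}
\|Sf\|\leq C(\|Q_1f\|+\|f\|).
\end{equation}
As in \eqref{eq:domain}, this extends to all $f\in H^1$ such that $f/|\cdot-x_k|\in L^2$ for all $k$.

Take $b=1$, and apply \eqref{eq:onebody} in the variable $x_1$ to
\[
f=\Psi-Jp_1\Psi=q_1\Psi-(J-1)p_1\Psi.
\]
This is allowed because $J\leq C|x_1-x_k|^\alpha$ for each $k$. By \eqref{eq:QJ},
\[
Q_1f=R_1-(J-1)V_1\Psi-J\xi p_1\Psi .
\]
After integration over the other variables, we get $\|S_1f\|\leq C(\eps+\|Z\Psi\|+\|Y\Psi\|)\leq C\eps$, by Corollary~\ref{coro:ZY}.

The exponential is Lipschitz on $(-\infty,C]$. The Gagliardo formula for the $H^{3/4}$ norm therefore gives $\|J-1\|_{H^{3/4}(\d x_1)}\leq CZ$. Since $u\in W^{1,\infty}$, we get $\|S_1(J-1)p_1\Psi\|\leq C\|Z\Psi\|\leq C\nu$. The first claim follows.

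For the second, $Z$ is bounded and does not depend on $x_1$. Hence $\|ZS_1\Psi\|\leq\|Su\|\|Z\Psi\|+C\|S_1q_1\Psi\|$.
\end{proof}

We next show that an expectation is of second order as soon as its classical counterpart is. For two functions $F,G$ on $H^4$, write $F\simeq G$ if, for all $\psi\in H^4$ orthogonal to $u$,
\[
F(u+\lambda\psi)-G(u+\lambda\psi)=O(\lambda^2)\qquad\text{as }\lambda\to0\text{ in }\R .
\]
For instance, $\|\phi\|^2\simeq1$. For a sesquilinear form $\fa$ on $H^{3/4}(\R^6)$, set
\[
\fa[\Psi]=\int\fa\big(\Psi(\cdot,y),\Psi(\cdot,y)\big)\d y,\qquad y=(x_4,\dots,x_N).
\]
We call $\phi\mapsto\fa(\phi^{\otimes3},\phi^{\otimes3})$ the \emph{symbol} of $\fa$. Put $\eps_0=\nu$ and $\eps_{3/4}=\eps$.

\begin{lemma}\label{le:symbol}
Let $s,s'\in\{0,\frac34\}$, and assume that
\[
|\fa(f,g)|\leq c\big(\|f\|_{H^s}\|g\|_{H^{s'}}+\|f\|_{H^{s'}}\|g\|_{H^s}\big).
\]
If the symbol of $\fa$ is $\simeq0$, then $|\fa[\Psi]|\leq Cc\,\eps_s\eps_{s'}$.
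\end{lemma}
\begin{proof}
Let $\mathbf u=u^{\otimes3}$, and write $\Psi=\mathbf u\otimes\Phi+\Psi^\perp$ with $\Psi^\perp=(1-p_1p_2p_3)\Psi$. We have $1-p_1p_2p_3=q_1+p_1(1-p_2p_3)$. By Lemma~\ref{le:sobolev} and symmetry, $\int\|\Psi^\perp(\cdot,y)\|_{H^s}^2\d y\leq C\eps_s^2$. Thus $|\fa[\Psi^\perp]|\leq Cc\,\eps_s\eps_{s'}$. Since $\fa(\mathbf u,\mathbf u)=0$,
\[
\fa[\Psi]-\fa[\Psi^\perp]=\fa(\omega,\mathbf u)+\fa(\mathbf u,\omega),\qquad\omega=\int\Psi^\perp(\cdot,y)\overline{\Phi(y)}\d y .
\]
Decompose $\omega$ into the components $\omega_I=\prod_{j\in I}q_j\prod_{j\notin I}p_j\,\omega$, for nonempty $I\subset\{1,2,3\}$.

As $\omega$ is symmetric, the components with $|I|=1$ add up to the derivative of $(u+\lambda\psi)^{\otimes3}$ at $\lambda=0$, for some $\psi\in H^4$ orthogonal to $u$. Their contribution is the derivative of the symbol in the direction $\psi$, which is zero.

Assume now $|I|\geq2$, say $1,2\in I$. For $f\in L^2(\R^6)$ of norm one,
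\[
\ip f{S_1\omega_I}=\ip{q_2G\Psi}{S_1q_1\Psi},
\]
where $G$ is $q_3\kb f{\mathbf u}$ if $3\in I$ and $p_3\kb f{\mathbf u}$ otherwise. The vector $S_1q_1\Psi$ is symmetric in $x_2,x_4,\dots,x_N$, so we may average $q_2G\Psi$ over these indices. Lemmas~\ref{le:average} and~\ref{le:sobolev} give $\|S_1\omega_I\|\leq C\nu\eps$. The same holds with $S_j$ for any $j\in I$. Without $S_1$, the argument gives $\|\omega_I\|\leq C\nu^2$. In a variable outside $I$, the function $\omega_I$ is a multiple of $u$. Hence $\|\omega_I\|_{H^s}\leq C\nu\eps_s$ for both values of $s$, and the lemma follows.
\end{proof}

One example will be used twice. For $g\in H^1(\R^2)$ and $G=\kb gu$, let $\mathfrak r_g$ be the form of $(D_1^*+\overline{K_{12}}-V_1^*)G_1$. Integration by parts and symmetry give
\begin{equation}\label{eq:r}
\mathfrak r_g[\Psi]=\ip{R_1}{G_1\Psi},\qquad\mathfrak r_g(\phi^{\otimes3},\phi^{\otimes3})\simeq\ip{Q^\phi\phi-v}g .
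\end{equation}
Since $K\in L^{4/3}+L^\infty$ and $H^{3/4}\subset L^8$, H\"older's inequality in $x_1$ gives
\begin{equation}\label{eq:rbound}
|\mathfrak r_g(f,f')|\leq C\|g\|_{H^1}\|f\|_{H^{3/4}}\|f'\| .
\end{equation}

\subsection{Strategy for Theorem~\ref{th:main}}
The energy per particle differs from $\E(u)$ by a term which is linear in the excitations. This term is the expectation of
\[
L=\kb{q\E'(u)}u+\kb u{q\E'(u)} .
\]
For a constant $\Lambda\geq1$ to be chosen, set $M=L+\Lambda p$. This self-adjoint operator is a finite sum of operators $\kb f{f'}$, where $f$ and $f'$ lie in $C(\R,H^2)\cap C^1(\R,L^2)$. Its dressed version is
\[
\widehat M=JM_1J-m(x_1)+\int m\rho,\qquad m=w*\big(2\Re(\bar u\,Mu)\big).
\]
The function $m$ compensates the first order effect of $J$. The theorem reduces to three lemmas.

\begin{lemma}\label{le:energy}
There is a constant $C_1$ such that
\[
\Big|\|Q_1\Psi\|^2-\E(u)-\ip\Psi{L_1\Psi}-\|R_1\|^2\Big|\leq C_1\nu\eps .
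\]
\end{lemma}

\begin{lemma}\label{le:dress}
There is a constant $C_2$, depending on $\Lambda$ but not on $b$, such that
\[
|\ip\Psi{(\widehat M-M_1)\Psi}|\leq C_2b^{1/2}\nu^2 .
\]
\end{lemma}

\begin{lemma}\label{le:derivative}
The operator $\widehat M$ is bounded on $\F$. There is a constant $C_3$, depending on $\Lambda$ and $b$, such that
\begin{equation}\label{eq:derivative}
\Big|\ip\Psi{(\partial_t\widehat M)\Psi}-2\Im\sum_j\ip{Q_j\Psi}{Q_j\widehat M\Psi}\Big|\leq C_3\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}[These lemmas imply Theorem~\ref{th:main}]
Take $\Lambda=2+C_1^2/2$, then $b$ such that $C_2b^{1/2}\leq1$. Define
\[
\mathcal G(t)=\|Q_1\Psi_t\|^2-\E(u_t)+\Lambda\big(1+\tfrac1N\big)-\ip{\Psi_t}{\widehat M(t)\Psi_t} .
\]
By Lemmas~\ref{le:energy} and~\ref{le:dress},
\[
\big|\mathcal G-\eps^2-(\Lambda-1)\nu^2\big|\leq C_1\nu\eps+\nu^2\leq\tfrac12\eps^2+(\Lambda-1)\nu^2 .
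\]
Thus $\frac12\eps^2\leq\mathcal G\leq2\Lambda\eps^2$.

The first three terms of $\mathcal G$ are constant in time. The map $t\mapsto\widehat M(t)$ is $C^1$ for the operator norm on $L^2$. The map $t\mapsto\Psi_t$ is continuous in $\F$ and $C^1$ in the dual of $\F$. Since each $\widehat M(t)$ is bounded on $\F$, the last expectation in $\mathcal G$ is differentiable, and its derivative is the quantity estimated in \eqref{eq:derivative}. Hence $|\mathcal G'|\leq2C_3\mathcal G$, and Gr\"onwall's lemma gives
\begin{equation}\label{eq:stability}
\eps(\Psi_t,u_t)^2\leq4\Lambda e^{2C_3T}\,\eps(\Psi_0,u_0)^2,\qquad|t|\leq T .
\end{equation}
The left-hand side is at least $1-\ip{u_t}{\gamma_tu_t}$.

At time $0$, let $d=\tr|\gamma_0-p|$. Then $\nu^2\leq d+1/N$. Since $\tr(Lp)=0$, we also have $|\ip{\Psi_0}{L_1\Psi_0}|\leq Cd$. Lemma~\ref{le:energy} now bounds $\eps(\Psi_0,u_0)^2$ by the right-hand side of \eqref{eq:main}.
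\end{proof}

\subsection{Proof of Lemma~\ref{le:energy}}
The quantity to estimate equals
\[
2\Re\ip{R_1}{V_1\Psi}+\|V_1\Psi\|^2-\E(u)-\ip\Psi{L_1\Psi}.
\]
By \eqref{eq:r} and \eqref{eq:rbound} with $g=v$, it is $\fa[\Psi]$ for a form which satisfies the bound of Lemma~\ref{le:symbol} with $(s,s')=(\frac34,0)$. The symbol of this form is
\begin{align*}
&\simeq2\Re\ip{Q^\phi\phi-v}v+\|v\|^2-\E(u)-\ip\phi{L\phi}\\
&=\E(\phi)-\E(u)-\ip\phi{L\phi}-\|Q^\phi\phi-v\|^2 .
\end{align*}
For $\phi=u+\lambda\psi$ with $\psi\perp u$, we have $\ip\phi{L\phi}=2\lambda\Re\ip\psi{\E'(u)}$ and $Q^\phi\phi-v=O(\lambda)$. The symbol is therefore $\simeq0$, and Lemma~\ref{le:symbol} applies.\qed

\subsection{Proof of Lemma~\ref{le:dress}}
For any operator $B$,
\begin{equation}\label{eq:taylor}
JBJ-B-\zeta B-B\zeta=(J-1)B(J-1)+(J-1-\zeta)B+B(J-1-\zeta).
\end{equation}
Take $B=M_1$ and fix $x_2,\dots,x_N$. The functions from which $M$ is built lie in $L^2\cap L^\infty$. By \eqref{eq:J}, the right-hand side of \eqref{eq:taylor} has norm at most $CZ^2$ on $L^2(\d x_1)$. Its expectation is thus bounded by $C\|Z\Psi\|^2\leq Cb^{1/2}\nu^2$.

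By symmetry, it remains to estimate the expectation of
\[
\zeta_{12}M_1+M_1\zeta_{12}-m(x_1)+\int m\rho .
\]
This operator has norm at most $C\|w\|\leq Cb$. Its symbol is
\[
\simeq\int\big(w*(|\phi|^2-\rho)\big)\,2\Re(\bar\phi\,M\phi)-\int m\,(|\phi|^2-\rho).
\]
As $|\phi|^2-\rho$ vanishes at $\phi=u$, we may replace $\bar\phi M\phi$ by $\bar uMu$. The two integrals then cancel, because $w$ is even. Lemma~\ref{le:symbol} with $s=s'=0$ bounds the expectation by $Cb\nu^2$.\qed

\subsection{Proof of Lemma~\ref{le:derivative}}
In this subsection, constants may depend on $\Lambda$ and $b$. Given a quantity $\mathcal A$ depending on $\Psi$ and a function $F$ of $\phi$, we write $\mathcal A\rightsquigarrow F$ if $\mathcal A=\fa[\Psi]+O(\eps^2)$, for a form $\fa$ of norm at most $C$ on $H^{3/4}(\R^6)$ whose symbol is $\simeq F$. This relation is preserved by linear combinations and by complex conjugation. By Lemma~\ref{le:symbol}, $\mathcal A\rightsquigarrow0$ implies $|\mathcal A|\leq C\eps^2$.

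The following lemma says that $J$ and $Q_j$ may be replaced by their classical values. Set
\[
J^\phi=\exp\big(w*(|\phi|^2-\rho)\big),\qquad\X=L^2(\R^2)\cap L^{8/3}(\R^2).
\]

\begin{lemma}\label{le:replace}
Let $B$ be an operator in the variable $x_1$, depending measurably on the parameter $x_2$, with $\|B\|_{\X\to L^2}\leq C$. Let $\Gamma^\phi=J_1^\phi BJ_1^\phi(\phi\otimes\phi)$.
\begin{enumerate}
\item[(i)] For $P\in\{1,V_1,V_2\}$, we have $\ip{P\Psi}{JBJ\Psi}\rightsquigarrow\ip{P(\phi\otimes\phi)}{\Gamma^\phi}$.
\item[(ii)] Let $\{j,l\}=\{1,2\}$. Assume also that $\|B\|_{\X\to\X}\leq C$, and that $g(x_j)=\int\overline{u(x_l)}\,\Gamma^u\d x_l$ satisfies $\|g\|_{H^1}\leq C$. Then $\ip{Q_j\Psi}{JBJ\Psi}\rightsquigarrow\ip{Q_j^\phi(\phi\otimes\phi)}{\Gamma^\phi}$.
\end{enumerate}
Both statements also hold when $J$ and $J^\phi$ are replaced by $1$.
\end{lemma}
\begin{proof}
For fixed $x_2,\dots,x_N$, the H\"older and Sobolev inequalities give
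\begin{equation}\label{eq:holder}
\|\zeta f\|_\X\leq CZ\|Sf\|,\qquad\|\zeta^2f\|_\X\leq CZ^2\|Sf\|,\qquad\|\zeta f\|\leq CZ\|f\|_\X .
\end{equation}
The first bound also holds for $\zeta_{1k}$, with a constant in place of $Z$.

(i) We first check that $\|ZS_1P\Psi\|\leq C\eps$. For $P=1$, this is Lemma~\ref{le:sobolev}. For $P=V_1$, it follows from Corollary~\ref{coro:ZY}. For $P=V_2$, note that $Z$ differs by at most $C/N$ from a function which does not depend on $x_2$, namely the one obtained by omitting $\zeta_{12}$. Since $\|S_1\Psi\|\leq C(1+\eps)$, the claim reduces to the case $P=1$.

By \eqref{eq:J} and \eqref{eq:holder}, the right-hand side of \eqref{eq:taylor} contributes at most $C\|ZS_1P\Psi\|\|ZS_1\Psi\|\leq C\eps^2$ to $\ip{P\Psi}{JBJ\Psi}$. In the terms linear in $\zeta$, all the $\zeta_{1k}$ with $k\geq3$ contribute equally. Replacing $\zeta_{12}$ by $\zeta_{13}$ costs at most $CN^{-1}\|S_1\Psi\|^2\leq C\eps^2$. Hence
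\[
\ip{P\Psi}{JBJ\Psi}=\ip{P\Psi}{(B+\zeta_{13}B+B\zeta_{13})\Psi}+O(\eps^2).
\]
The form on the right is bounded on $H^{3/4}(\R^6)$. In its symbol, $\zeta_{13}$ becomes $w*|\phi|^2-\|\phi\|^2w*\rho$. For $\phi=u+\lambda\psi$ with $\psi\perp u$, this function is $J^\phi-1+O(\lambda^2)$ in $L^\infty$. This proves (i).

(ii) Write $Q_j\Psi=V_j\Psi+R_j$. The first part is covered by (i). Since $\|R_j\|\leq\eps$, we may change $JBJ\Psi$ by $O(\eps)$ in $L^2$ when we pair it with $R_j$.

We have $JBJ-B=JB(J-1)+(J-1)B$, so \eqref{eq:holder} gives $\|(JBJ-B)\Psi\|\leq C\|ZS_1\Psi\|\leq C\eps$. Also, $\|B(1-p_1p_2)\Psi\|\leq C\|S_1(q_1+p_1q_2)\Psi\|\leq C\eps$. We are left with $\ip{R_j}{Bp_1p_2\Psi}$.

The operator $Bp_1p_2$ is bounded, and $R_j$ is symmetric in the variables other than $x_j$. Lemma~\ref{le:average} thus gives $|\ip{R_j}{q_lBp_1p_2\Psi}|\leq C\eps\nu$. Finally, $p_lBp_1p_2=G_jp_l$ with $G=\kb gu$, and $\|G_jq_l\Psi\|\leq C\nu$. By \eqref{eq:r} and \eqref{eq:rbound},
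\[
\ip{R_j}{JBJ\Psi}=\mathfrak r_g[\Psi]+O(\eps^2)\rightsquigarrow\ip{Q^\phi\phi-v}g\simeq\ip{(Q^\phi_j-V_j)(\phi\otimes\phi)}{\Gamma^\phi}.
\]
The last step holds because $Q^\phi\phi-V\phi$ vanishes at $\phi=u$. Adding (i) with $P=V_j$ proves (ii).

The last assertion is the same proof with $\zeta=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:derivative}]
\emph{The exact commutator.} Let $\Psi\in C_c^\infty(\Omega_N)$, not necessarily symmetric. Then $JM_1J\Psi$ is a finite sum of functions $Jf(x_1)\Theta(x_2,\dots,x_N)$, where $f\in H^2$ and $\Theta$ is Lipschitz with compact support in $\Omega_{N-1}$. We have $J\leq C\min(|x_1-x_k|,1)^\alpha$ for each $k$, and $|\nabla J|\leq CJ(1+\sum_k|x_1-x_k|^{-1})$. As $\alpha>0$, these functions lie in $\F$ by \eqref{eq:domain}.

For $k\geq2$, define
\[
B^{\mathrm I}_k=\big(D_1+K^<*\rho(x_1)+K^>_{1k}\big)M_1,\qquad B^{\mathrm{II}}_k=K^>_{k1}M_1-M_1(K+K^<)_{k1}.
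\]
By \eqref{eq:QJ},
\begin{equation}\label{eq:comm1}
Q_1JM_1J=\frac1{N-1}\sum_{k\geq2}JB_k^{\mathrm I}J .
\end{equation}
The operator $Q_k'=Q_k-\frac1{N-1}K_{k1}$ does not involve $x_1$, so it commutes with $M_1$. From $D_k\zeta=-\frac1{N-1}K^<_{k1}$, we get
\[
Q_kJ=J\Big(Q_k'+\frac{K^>_{k1}}{N-1}\Big),\qquad Q_k'J=J\Big(Q_k-\frac{(K+K^<)_{k1}}{N-1}\Big).
\]
Therefore
\begin{equation}\label{eq:comm2}
Q_kJM_1J=JM_1JQ_k+\frac1{N-1}JB_k^{\mathrm{II}}J .
\end{equation}
The singular multiplier $K^<_{k1}$ occurs only to the right of $M_1$, where it is integrated against a bounded function. Since $K^<\in L^{8/5}$ and $K^>\in L^\infty$, both $B^{\mathrm I}_k$ and $B^{\mathrm{II}}_k$ are bounded on $\X$, uniformly in $x_k$. By \eqref{eq:onebody}, \eqref{eq:comm1} and \eqref{eq:comm2}, the operator $JM_1J$ is bounded on $\F$. So is multiplication by the bounded Lipschitz function $m(x_1)$. This proves the first claim.

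Now let $\Psi$ be symmetric, and call $\mathcal A$ the quantity estimated in \eqref{eq:derivative}. The terms $\ip{Q_k\Psi}{JM_1JQ_k\Psi}$ are real, and so are those in which $m$ is not differentiated. Hence
\begin{align*}
\mathcal A={}&\ip\Psi{JM_1'J\Psi}-\Big\langle\Psi,\partial_t\Big(m(x_1)-\int m\rho\Big)\Psi\Big\rangle\\
&-2\Im\Big(\ip{Q_1\Psi}{JB_2^{\mathrm I}J\Psi}+\ip{Q_2\Psi}{JB_2^{\mathrm{II}}J\Psi}-\ip{Q_1\Psi}{(Dm)(x_1)\Psi}\Big),
\end{align*}
where $M'=\partial_tM-(w*\partial_t\rho)M-M(w*\partial_t\rho)$ is bounded on $L^2$.

\emph{Its symbol.} Set $n^\phi=\overline{J^\phi\phi}\;MJ^\phi\phi$. We apply Lemma~\ref{le:replace}(i) to the first line, and Lemma~\ref{le:replace}(ii) to the three terms of the second. The three functions $g$ are
\[
Q^uMu,\qquad\big(K^>*n^u-(K+K^<)*\overline{n^u}\big)u,\qquad(Dm)u .
\]
They are bounded in $H^1$, since $Mu\in H^2$ and $n^u,\nabla n^u\in L^1\cap L^4$. Define
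\[
F_t(\phi)=\ip{J^\phi\phi}{MJ^\phi\phi}-\int m\,(|\phi|^2-\rho),
\]
which depends on $t$ through $M$, $m$ and $\rho$. Using $Q^\phi J^\phi=J^\phi(D+K^<*\rho+K^>*|\phi|^2)$, we obtain $\mathcal A\rightsquigarrow\dot F$, where
\[
\dot F(\phi)=\partial_tF_t(\phi)-2\Im\Big\langle Q^\phi\phi,\ Q^\phi J^\phi MJ^\phi\phi+\big(K^>*n^\phi-(K+K^<)*\overline{n^\phi}-Dm\big)\phi\Big\rangle .
\]
The gradient of $F_t$ is
\[
F_t'(\phi)=J^\phi MJ^\phi\phi+\big(w*(n^\phi+\overline{n^\phi})-m\big)\phi .
\]
Insert $\psi=F_t'(\phi)$ in \eqref{eq:gradient}, and note that
\[
K*(n-\bar n)+Dw*(n+\bar n)=K^>*n-(K+K^<)*\bar n .
\]
This gives $\dot F(\phi)=\partial_tF_t(\phi)-2\Im\ip{\E'(\phi)}{F_t'(\phi)}$. In other words, $\dot F$ is the derivative of $F_t$ along the vector field $-i\E'$ of \eqref{eq:css}.

\emph{The symbol vanishes to second order.} Let $\mu_s=\ip{u_s}{\E'(u_s)}$, which is real and $C^1$ in $s$. By the choice of $m$ and $M$,
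\[
F_s(u_s)=\Lambda,\qquad F_s'(u_s)=Mu_s=\E'(u_s)+(\Lambda-\mu_s)u_s .
\]
We can thus write
\[
F_s(u_s+\eta)=\Lambda+\E(u_s+\eta)-\E(u_s)+(\Lambda-\mu_s)\big(\|u_s+\eta\|^2-1\big)+E(s,\eta),
\]
where $E(s,\cdot)$ and its differential vanish at $\eta=0$, for every $s$. The function $E$ is smooth in $\eta\in H^2$, and it is $C^1$ in $s$ together with its derivatives in $\eta$. Hence $\partial_sE=O(\|\eta\|_{H^2}^2)$ and $\d_\eta E=O(\|\eta\|_{H^2})$.

Let $\phi=u_t+\lambda\psi$, with $\psi\in H^4$ orthogonal to $u_t$, and set
\[
\eta_s=\lambda\psi-i(s-t)\big(\E'(\phi)-\E'(u_t)\big).
\]
Both $\eta_t$ and $\partial_s\eta_s$ are $O(\lambda)$ in $H^2$. At $s=t$, the curve $u_s+\eta_s$ passes through $\phi$ with velocity $-i\E'(\phi)$. Its energy and its norm therefore have zero derivative there, and
\[
\dot F(\phi)=\frac{\d}{\d s}\Big|_{s=t}F_s(u_s+\eta_s)=-(\partial_t\mu_t)\big(\|\phi\|^2-1\big)+O(\lambda^2)=O(\lambda^2).
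\]
Thus $\mathcal A\rightsquigarrow0$, which gives \eqref{eq:derivative}.
\end{proof}

\section{Estimates for all times}
Theorem~\ref{th:uniform} follows from \eqref{eq:stability} and two lemmas. From now on, $b$ is the parameter of $\Psi^b$. It is unrelated to the value chosen in the proof of \eqref{eq:stability}, and constants do not depend on it.

\begin{lemma}\label{le:data}
Let $u_0\in H^4$ be normalised. There are $b_0\in(0,\frac12)$ and $C$ such that for all $N\geq4$ and $b\leq b_0$, we have $\Psi^b\in\F$ and
\[
\|\Psi^b-u_0^{\otimes N}\|^2\leq Cb,\qquad\eps(\Psi^b,u_0)^2\leq C\,\frac{\log(1/b)}N .
\]
\end{lemma}

The second lemma is the conformal symmetry of \cite{Jac,JP}, which we check for the Friedrichs extension. Fix $\sigma\in\{\pm1\}$. For $\sigma t\geq0$, set $\ell=1+|t|$, and define a unitary operator on $L^2(\R^2)$ by
\[
(\mathcal U_tf)(x)=\ell^{-1}e^{i\sigma|x|^2/(4\ell)}f(x/\ell).
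\]

\begin{lemma}\label{le:conformal}
For $\sigma t\geq0$, we have $e^{-itH_N}\mathcal U_0^{\otimes N}=\mathcal U_t^{\otimes N}e^{-i(t/\ell)H_N}$.
\end{lemma}

\begin{proof}[Lemmas~\ref{le:data} and~\ref{le:conformal} imply Theorem~\ref{th:uniform}]
Let $\tilde u$ be the solution of \eqref{eq:css} started from $\tilde u_0=\mathcal U_0^{-1}u_0$, which is a Schwartz function. Let $\tilde\Psi^b$ be the correlated state built on $\tilde u_0$. Since $|\tilde u_0|=|u_0|$, we have $\Psi^b=\mathcal U_0^{\otimes N}\tilde\Psi^b$. By Lemma~\ref{le:conformal},
\[
\Psi_t=\mathcal U_t^{\otimes N}e^{-isH_N}\tilde\Psi^b,\qquad s=t/\ell\in(-1,1).
\]
Apply \eqref{eq:stability} with $T=1$, and Lemma~\ref{le:data}, to $\tilde u$. With $u_t^*=\mathcal U_t\tilde u_s$, we get
\begin{equation}\label{eq:star}
1-\ip{u_t^*}{\gamma_tu_t^*}\leq C\,\frac{\log(1/b)}N\qquad\text{for all }\sigma t\geq0,
\end{equation}
where $C$ does not depend on $t$.

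Now fix $t$ and $b$, and let $N\to\infty$. The same two results applied to $u$, with $T\geq|t|$, give $\ip{u_t}{\gamma_tu_t}\to1$. By \eqref{eq:star}, the operator $\kb{u_t}{u_t}+\kb{u_t^*}{u_t^*}$ has norm $2$, so the two projections are equal. We can therefore replace $u_t^*$ by $u_t$ in \eqref{eq:star}. Multiplying by $N$ and taking both values of $\sigma$ gives the theorem.
\end{proof}

\begin{proof}[Theorem~\ref{th:uniform} implies Corollary~\ref{coro:product}]
By unitarity and Markov's inequality,
\[
\|\mathbf 1_{\N_t\geq k}\Psi_t\|^2\leq2\|u_0^{\otimes N}-\Psi^b\|^2+2\|\mathbf 1_{\N_t\geq k}e^{-itH_N}\Psi^b\|^2\leq Cb+C\,\frac{\log(1/b)}k .
\]
The choice $b=b_0/k$ gives the first estimate. Summing it against $k^{-1/2}$ shows that $\ip{\Psi_t}{(\N_t+1)^{1/2}\Psi_t}\leq C$.

Let $\Psi^{(k)}=\mathbf 1_{\N_t=k}\Psi_t$, so that $\|q_1\Psi^{(k)}\|^2=\frac kN\|\Psi^{(k)}\|^2$. For a unit vector $f\perp u_t$, the operator $(\kb{u_t}f)_1$ lowers $\N_t$ by one. Hence
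\[
|\ip f{\gamma_tu_t}|\leq\sum_{k\geq1}\sqrt{k/N}\,\|\Psi^{(k-1)}\|\|\Psi^{(k)}\|\leq N^{-1/2}\ip{\Psi_t}{(\N_t+1)^{1/2}\Psi_t}.
\]
The second estimate follows, since $\tr|\gamma_t-p|\leq2\|q\gamma_tu_t\|+\frac2N\ip{\Psi_t}{\N_t\Psi_t}$ and $\N_t/N\leq(\N_t/N)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:data}]
Write $u=u_0$. Since $u$ is bounded and $\alpha>0$, \eqref{eq:domain} gives $\Psi^b\in\F$. Let $\mathbb E$ be the expectation under which $x_1,\dots,x_N$ are independent with density $\rho$. Set
\[
\tilde w(x,y)=w(x-y)-w*\rho(x)-w*\rho(y)+\int\rho\,(w*\rho),\qquad U=\frac1{N-1}\sum_{j<k}\tilde w(x_j,x_k).
\]
The kernel $\tilde w$ is centred in each variable. It satisfies $\tilde w\leq C$ and $\sup_y\|\tilde w(\cdot,y)\|_{L^2(\rho)}\leq Cb$. We have $\Psi^b=c\,e^Uu^{\otimes N}$, and $c\leq1$ by Jensen's inequality.

We first prove that $\mathbb E[e^{4U}]\leq C$ for small $b$, by the usual decoupling argument \cite{dlPG}. For $I\subset\{1,\dots,N\}$, let
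\[
h_I(x)=\frac1{N-1}\sum_{k\notin I}\tilde w(x,x_k),\qquad U_I=\sum_{j\in I}h_I(x_j).
\]
The variable $U$ is the average of $2U_I$ over all $I$. Hence $\mathbb E[e^{4U}]\leq\max_I\mathbb E[e^{8U_I}]$. Since $h_I\leq C$ and $\int h_I\rho=0$, we have $\int e^{8h_I}\rho\leq1+C\|h_I\|_{L^2(\rho)}^2$. Integrating first over $(x_j)_{j\in I}$ gives
\[
\mathbb E[e^{8U_I}]\leq\mathbb E\big[\exp\big(CN\|h_I\|_{L^2(\rho)}^2\big)\big].
\]
By Lemma~\ref{le:pinelis}, $\mathbb P(N\|h_I\|_{L^2(\rho)}^2\geq r)\leq2e^{-r/(Cb^2)}$. The expectation is thus bounded for $b\leq b_0$, if $b_0$ is small enough.

The terms of $U$ are orthogonal, so $\mathbb E[U^2]\leq Cb^2$. From $(e^U-1)^2\leq|U|(1+e^{2U})$ and the Cauchy--Schwarz inequality, we get $\|(e^U-1)u^{\otimes N}\|^2\leq Cb$. Normalisation at most doubles the distance to $u^{\otimes N}$. This proves the first estimate.

For the second, note that $U'=U-\zeta$ does not depend on $x_1$. Since $|\int\zeta\rho\d x_1|\leq C$, Jensen's inequality in $x_1$ gives $\mathbb E[e^{4U'}]\leq C\,\mathbb E[e^{4U}]\leq C$. We have $\Psi^b=Ju(x_1)\Theta$ with $\Theta=c\,e^{U'}u^{\otimes(N-1)}$. By \eqref{eq:QJ}, with scalar products taken in $x_1$,
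\[
q_1\Psi^b=q_1(J-1)u\,\Theta,\qquad R_1=\big((J-1)v-\ip u{(J-1)u}v+J\xi u\big)\Theta .
\]
Consequently,
\[
\|q_1\Psi^b\|^2+\|R_1\|^2\leq C\,\mathbb E\big[(Z^2+Y^2)e^{2U'}\big]\leq C\,\mathbb E[Z^4+Y^4]^{1/2}\leq C\,\frac{\log(1/b)}N ,
\]
where the last step uses \eqref{eq:h} and Lemma~\ref{le:pinelis}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:conformal}]
It suffices to test the identity on $\Theta_0\in C_c^\infty(\Omega_N)$. Let $\Theta_s=e^{-isH_N}\Theta_0$ and $\Phi_t=\mathcal U_t^{\otimes N}\Theta_{t/\ell}$. Write $\mathbf x=(x_1,\dots,x_N)$.

For $\theta=\min(|\mathbf x|,r)$, we have
\[
\Big|\frac{\d}{\d s}\|\theta\Theta_s\|^2\Big|=4\Big|\Im\sum_j\ip{Q_j\Theta_s}{\theta(D_j\theta)\Theta_s}\Big|\leq4\|H_N^{1/2}\Theta_0\|\,\|\theta\Theta_s\| .
\]
Letting $r\to\infty$ shows that $\||\mathbf x|\Theta_s\|$ is locally bounded in $s$. For real $a$, the functions $e^{ia\theta^2}\Theta_s$ are then bounded in $\F$, uniformly in $r$. Their limit $e^{ia|\mathbf x|^2}\Theta_s$ thus lies in $\F$, with the same bound. Dilations also preserve $\F$. Hence $t\mapsto\Phi_t$ is continuous in $L^2$ and locally bounded in $\F$.

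On $\Omega_N$, we have $H_N=-\Delta-2i\mathbf A\cdot\nabla+|\mathbf A|^2$, where the vector field $\mathbf A$ on $\R^{2N}$ is homogeneous of degree $-1$. Moreover,
\[
\mathbf x\cdot\mathbf A=\alpha\sum_{j<k}(x_j-x_k)\cdot\ba(x_j-x_k)=0,
\]
so $\mathbf A\cdot\nabla$ annihilates the quadratic phase. As for the free Schr\"odinger equation, the chain rule then gives
\[
(i\partial_t-H_N)\Phi_t=\ell^{-2}\,\mathcal U_t^{\otimes N}\big((i\partial_s-H_N)\Theta_s\big)\big|_{s=t/\ell}=0
\]
in the sense of distributions. This means that, for all $f\in C_c^\infty(\Omega_N)$,
\[
\ip f{\Phi_t-\Phi_0}=-i\int_0^t\sum_j\ip{Q_jf}{Q_j\Phi_\tau}\d\tau .
\]
By density, this holds for all $f\in\F$. Taking $f$ in the range of $\mathbf 1_{H_N\leq E}$, on which $H_N$ is bounded, we obtain $\mathbf 1_{H_N\leq E}\Phi_t=e^{-itH_N}\mathbf 1_{H_N\leq E}\Phi_0$. It remains to let $E\to\infty$.
\end{proof}

\end{document}
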